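\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defin}[theor]{Definition}
\newtheorem{quest}[theor]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\MT}{\mathrm{MTSO}(2)}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SG}{\mathfrak S}

\title{The order of the odd Miller--Morita--Mumford classes\\ on the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classes $\kappa_{2m-1}$ vanish in the rational cohomology of the Torelli group. We show that they do not all vanish integrally. If the genus is large and $\ell>12m-6$ is prime, the order of $\kappa_{2m-1}$ has the same $\ell$-part as the numerator of the Bernoulli number $B_{2m}$. In particular, the homology of the Torelli group contains odd torsion.
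\end{abstract}

\section{Introduction}

Let $\Sigma_g$ be a compact oriented surface of genus $g\geqslant 3$ with one boundary component, and let $\Gamma_g$ be its mapping class group. The action on $H_1(\Sigma_g;\Z)$ gives a surjection $\Gamma_g\to G_g:=\Sp_{2g}(\Z)$, whose kernel $I_g$ is the Torelli group. We write $\bar\Gamma_g$ and $\bar I_g$ for the corresponding groups of the closed surface.

For $i\geqslant 1$, let $\kappa_i\in H^{2i}(\bar\Gamma_g;\Z)$ be the Miller--Morita--Mumford class, that is, the fibre integral of the $(i+1)$-st power of the first Chern class of the vertical cotangent bundle. We use the same symbol for its pull-backs to $\Gamma_g$, $\bar I_g$ and $I_g$. Let $\mathbb E$ be the Hodge bundle. It comes from $BG_g$ and is therefore trivial on the Torelli group. The formula of Mumford and Morita \cite{Mumford,Morita}
\begin{equation}\label{mumford}
\ch_{2m-1}(\mathbb E)=\frac{B_{2m}}{(2m)!}\,\kappa_{2m-1}
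\end{equation}
then shows that $\kappa_{2m-1}$ vanishes in $H^*(\bar I_g;\mathbb Q)$. Here $B_j$ is the $j$-th Bernoulli number. We shall also need the integers
$$
T_j:=\prod_{p\text{ prime}}p^{\lfloor j/(p-1)\rfloor},\qquad
D_m:=T_{2m}\frac{|B_{2m}|}{(2m)!}.
$$
The first six values of $D_m$ are $1,1,2,3,10,1382$.

This article is concerned with the following question.

\begin{quest}\label{question}
Do the classes $\kappa_{2m-1}$ vanish in the integral cohomology of the Torelli group?
\end{quest}

Here is what is known. Integral forms of \eqref{mumford} were studied by Akita \cite{Akita}, Pappas \cite{Pappas} and Madsen \cite{Madsen}. On the Torelli group, such formulae give only upper bounds for the order of $\kappa_{2m-1}$. For the whole mapping class group, the stable divisibility of $\kappa_i$ is determined in \cite{GMT} and the order of $c_g(\mathbb E)$ in \cite{BZ}; both are governed by denominators of Bernoulli numbers. Johnson \cite{Johnson} computed $H_1(I_g;\Z)$, whose torsion subgroup has exponent $2$. We know of no earlier example of odd torsion in the stable homology of $I_g$. Gaifullin \cite{Gaifullin} has recently shown that $H_k(\bar I_g;\Z)$ is finitely generated for large $g$. Combined with the work of Kupers and Randal-Williams \cite{KRW}, this determines the stable rational cohomology of the Torelli group.

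We answer Question \ref{question} in the negative.

\begin{theor}\label{main}
Let $m\geqslant 1$ and let $\mathcal I_g$ be either $I_g$ or $\bar I_g$.
\begin{description}
\item[(a)] The equality $D_m\cdot\kappa_{2m-1}=0$ holds in $H^{4m-2}(\mathcal I_g;\Z)$.
\item[(b)] Let $\ell>12m-6$ be a prime and let $\ell^\nu$ be the largest power of $\ell$ dividing the numerator of $B_{2m}$. For all sufficiently large $g$, the $\ell$-part of the order of $\kappa_{2m-1}$ in $H^{4m-2}(\mathcal I_g;\Z)$ is exactly $\ell^\nu$.
\item[(c)] Under the hypotheses of {\rm (b)}, the group $H_{4m-3}(\mathcal I_g;\Z)$ contains an element of order $\ell^\nu$.
\item[(d)] For all sufficiently large $g$, the order of $\kappa_{11}$ in $H^{22}(\mathcal I_g;\Z)$ is $691$ or $1382$.
\end{description}
\end{theor}

For instance, in large genus the groups $H_{21}$, $H_{29}$, $H_{33}$ and $H_{37}$ of the Torelli group contain elements of orders $691$, $3617$, $43867$ and $283\cdot 617$ respectively.

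Part (a) follows directly from the theorem of Pappas, and (c) and (d) follow from (a) and (b). To prove (b), we first construct a cycle detecting $\kappa_{2m-1}$ in the homotopy fibre of $B\Gamma_\infty^+\to B\Sp_\infty(\Z)^+$. We then lift this cycle to the Torelli group. With rational coefficients, comparisons of this kind are made in \cite{ERW,KRW} by means of Borel's vanishing theorem. Two propositions take its place here. Proposition \ref{vanishing} is an $\ell$-local vanishing theorem for coefficient modules of small degree. It holds because multiplication by an integer $k$ acts on a certain homology group both as $k^j$ and as $k^{j+p}$. Proposition \ref{torelli} says that the homology groups of the Torelli group have small degree.

{\bf Remark (1).} We do not determine the $\ell$-part of the order of $\kappa_{2m-1}$ for the primes $\ell\leqslant 12m-6$ dividing $D_m$. Nor do we give an explicit lower bound for $g$ in (b).

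{\bf Remark (2).} The proof of (b) relies on Gaifullin's preprint \cite{Gaifullin}. Everything that we use from it is stated in Theorem \ref{gaifullin}.

Section \ref{recall} collects the results that we quote. Section \ref{proof} deduces Theorem \ref{main} from the two propositions, which are proved in Sections \ref{secvan} and \ref{sector}.

{\bf Notation.} We write $\Gamma$, $I$ and $G$ for the colimits of $\Gamma_g$, $I_g$ and $G_g$. The letter $\ell$ denotes an odd prime and $R:=\Z_{(\ell)}$. If $S$ is a set, $R[S]$ is the free $R$-module on $S$. A lattice is a free abelian group of finite rank.

\section{Recollections}\label{recall}

\subsection{Symplectic lattices}\label{lattices}

Let $V=\bigoplus_{i\geqslant 1}L_i$ be the orthogonal sum of the planes $L_i=\Z a_i\oplus\Z b_i$, where $\la a_i,b_i\ra=1$. We call the $L_i$ {\it handles}. Put $V_g:=\bigoplus_{i\leqslant g}L_i$ and $V^{>g}:=\bigoplus_{i>g}L_i$, so that $G_g=\Sp(V_g)$. Let $G^{>g}\subset G$ be the pointwise stabiliser of $V_g$.

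The group $G$ acts transitively on the isometric embeddings of a given unimodular symplectic lattice into $V$. It also acts transitively on the ordered bases of isotropic direct summands of a given rank. Shifting the handles identifies $G$ with $G^{>h}$, and on each $G_g$ this shift is conjugate to the inclusion. Hence $G^{>h}\to G$ induces an isomorphism on homology with trivial coefficients.

For $x\in V$, let $t_x(v):=v+\la v,x\ra x$. The transvections $t_x$ with $x$ primitive are conjugate and generate $G$, and every $t_x$ is a power of one of them. If $\la x,y\ra=0$, put
$$
E(x,y):=t_{x+y}t_x^{-1}t_y^{-1}:\ v\mapsto v+\la v,x\ra y+\la v,y\ra x .
$$
For $y,y'$ orthogonal to $x$, one has
\begin{equation}\label{eichler}
E(x,y)^2=t_{x+y}t_{x-y}^{-1},\qquad
E(x,y)E(x,y')=E(x,y+y')\,t_x^{\la y',y\ra}.
\end{equation}

\subsection{The homology of the Torelli group}

\begin{theor}[Gaifullin \cite{Gaifullin}]\label{gaifullin}
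Fix $k$. For all sufficiently large $g$, the group $H_k(\bar I_g;\Z)$ is finitely generated and is annihilated by $(t_x-1)^{k+1}$ for every primitive $x\in V_g$.
\end{theor}

\begin{cor}\label{bordered}
Fix $q$. For all sufficiently large $g$, the group $H_q(I_g;\Z)$ is finitely generated. It has a $G_g$-stable filtration of length six whose quotients are annihilated by $(t_x-1)^{q+1}$ for every $x\in V_g$.
\end{cor}

\begin{proof}
The Torelli group $I_g^*$ of the closed surface with a marked point is an extension of $\bar I_g$ by the surface group. So $H_q(I_g^*)$ is filtered by subquotients of $H_q(\bar I_g)$, $H_{q-1}(\bar I_g)\otimes V_g$ and $H_{q-2}(\bar I_g)$. All three are annihilated by $(t_x-1)^{q+1}$. The Gysin sequence of the central extension $\Z\to I_g\to I_g^*$ filters $H_q(I_g)$ by subquotients of $H_q(I_g^*)$ and $H_{q-1}(I_g^*)$.
\end{proof}

An {\it SI-module} is a functor $M$ from unimodular symplectic lattices and isometric embeddings to $R$-modules. We write $M_g:=M(V_g)$. The groups $H_q(I_g;R)$ form an SI-module $\mathcal H_q$.

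The {\it polynomial} SI-modules form the smallest class with the following two properties. It contains $M$ if $M_g=0$ for large $g$. It also contains $M$ if the map $M\to M(L_1\oplus-)$ is injective in large rank and has polynomial cokernel.

The {\it central stability homology} $\tilde H_p(M)_g$ is the homology of the complex
$$
\bigoplus_{f:V_{p+1}\to V_g}M\big(f(V_{p+1})^\perp\big)\qquad(p\geqslant -1).
$$
Here $f$ runs over the isometric embeddings, and the differential is the alternating sum of the maps that forget one handle of $V_{p+1}$.

\begin{theor}[Putman--Sam, Miller--Patzt--Wilson]\label{central}
\mbox{}
\begin{description}
\item[(a)] For each $g$ there is a homological spectral sequence with $E^2_{p,q}=\tilde H_p(\mathcal H_q)_g$. It satisfies $E^\infty_{p,q}=0$ when $g$ is sufficiently large in terms of $p+q$.
\item[(b)] If $M$ is polynomial and $p$ is fixed, then $\tilde H_p(M)_g=0$ for all sufficiently large $g$.
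\end{description}
\end{theor}

For the proof see \cite{MPW}. The spectral sequence originates in \cite{PS}, and a general form of (b) is given in \cite{MPP}.

An SI-module restricts, along $S\mapsto L_1^{\oplus S}$, to an {\it FI-module}, that is, a functor on finite sets and injections. If this FI-module is finitely generated, then $M$ is polynomial. Indeed, the kernel of $M\to M(L_1\oplus-)$ is finitely generated by the noetherian property \cite{CEFN}, so it vanishes in large rank. The cokernel is finitely generated in smaller degrees than $M$, and one concludes by induction.

\subsection{Stable moduli spaces of surfaces}

Let $\MT$ be the Thom spectrum of the negative of the universal bundle over $B\mathrm{SO}(2)$. It has one cell in each even dimension $\geqslant-2$.

\begin{theor}[Madsen--Weiss \cite{MW}]\label{mw}
There is an equivalence $B\Gamma^+\simeq\Omega_0^\infty\MT$, under which $\kappa_i$ comes from a generator of $H^{2i}(\MT;\Z)$.
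\end{theor}

Let $\mathbb T_d$ be the torus $V_d\otimes\mathbb R/\Z$. The space of maps $\Sigma_g\to\mathbb T_d$ sending the boundary to $0$ is equivalent to the set $\Hom(V_g,V_d)$. The moduli space of surfaces of genus $g$ with such a map is therefore the homotopy quotient of this set by $\Gamma_g$. We stabilise by attaching handles that are mapped to $0$.

\begin{theor}[Galatius--Randal-Williams]\label{grw}
Consider the components of these moduli spaces on which $V_g\to V_d$ is surjective. After passing to the colimit over $g$, the Pontryagin--Thom map is a homology equivalence from each component to a component of $\Omega^\infty(\MT\wedge\mathbb T_{d+})$.
\end{theor}

This is \cite[Theorem 1.5]{GRW} in dimension two, for the tangential structure $B\mathrm{SO}(2)\times\mathbb T_d\to B\mathrm O(2)$. The map is natural for automorphisms of $\mathbb T_d$.

\subsection{Riemann--Roch and $K$-theory}

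\begin{theor}[Pappas \cite{Pappas}]\label{pappas}
For a smooth projective family of curves over a smooth quasi-projective complex variety $S$, the equality
$$
\frac{T_{2m}}{(2m-1)!}\,\mathrm N_{2m-1}(\mathbb E)=\frac{T_{2m}B_{2m}}{(2m)!}\,\kappa_{2m-1}
$$
holds in $\mathrm{CH}^{2m-1}(S)$. Here $\mathrm N_j$ is the $j$-th Newton polynomial in the Chern classes.
\end{theor}

\begin{theor}[Dwyer--Weiss--Williams \cite{DWW}]\label{dww}
For $n>0$, the image of $\pi_n(B\Gamma^+)\to K_n(\Z)$ is contained in the image of the stable homotopy group $\pi_n^s$.
\end{theor}

Their index theorem applies to a smooth bundle of closed manifolds whose fibres have free homology. It identifies $\sum(-1)^i[H_i]$, in the $K(\Z)$-cohomology of the base, with the image of the Becker--Gottlieb class in stable cohomotopy. For a surface bundle this sum is $2-[H_1]$. The statement above follows because the plus construction does not change the suspension spectrum.

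\begin{theor}[Karoubi, Feng--Galatius--Venkatesh]\label{fgv}
For $n>0$, the map
$$
\pi_n(BG^+)\to K_n(\Z)\oplus\pi_n(B\mathrm U)
$$
given by the underlying lattice and by the Hodge bundle is split injective after inverting $2$.
\end{theor}

See \cite[\S3]{FGV}, where the image is identified with a sum of eigenspaces of the duality involutions.

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Proof of (a)}

The moduli stack of curves of genus $g$ is a quotient stack. Its cohomology in any fixed degree is thus computed by a smooth quasi-projective approximation carrying a family of curves. Hence the equality of Theorem \ref{pappas} holds in $H^{4m-2}(\bar\Gamma_g;\Z)$. Its left side vanishes on the Torelli group, where $\mathbb E$ is trivial.

\subsection{Proof of (b), (c) \& (d)}

Let $s_i\in G$ act by $-1$ on $L_i$ and trivially on the other handles. In $R[G]$, put
$$
\eta_i:=(1-s_i)/2,\qquad \eps_d:=\eta_1\cdots\eta_d .
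$$

\begin{defin}
An $R[G]$-module $M$ is {\rm tame} if each of its elements is fixed by some $G^{>h}$, and if there is an integer $c$ such that $(t_x-1)^cM=0$ for all $x\in V$. It has {\rm degree} $\leqslant d$ if $\eps_{d+1}M=0$.
\end{defin}

These properties pass to submodules and quotients. If $B$ is an $R$-module with trivial action, then $V^{\otimes d}\otimes B$ is tame of degree $\leqslant d$.

Let $A$ be the homotopy fibre of $BG\to BG^+$. It is an acyclic space, and every $G$-module is a local system on it.

\begin{prop}\label{vanishing}
If $M$ is tame of degree $\leqslant d$, then $H_p(A;M)=0$ for $0<p\leqslant\ell-2-d$.
\end{prop}

\begin{prop}\label{torelli}
Suppose that $\ell>2q+1$ and let $\Lambda$ be $R$ or $\Z/\ell^\nu$. Then $H_q(I;\Lambda)$ is tame of degree $\leqslant 3q$.
\end{prop}

We assume these for now. Put $n:=4m-2$, so that $\ell>3n$. The $\ell$-part of $D_m$ is $\ell^\nu$. By (a), only the lower bound in (b) remains to be proved, and we may suppose $\nu\geqslant1$. Let $\Lambda:=\Z/\ell^\nu$ and let $F$ be the homotopy fibre of $B\Gamma^+\to BG^+$.

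\begin{lemma}\label{cycle}
There is a class $y\in H_n(F;\Lambda)$ on which $\kappa_{2m-1}$ takes an invertible value.
\end{lemma}

\begin{proof}
The groups $\pi_j^s\otimes R$ vanish for $0<j<2\ell-3$, and $n+2<2\ell-3$. So the Hurewicz map of $\MT$ in degree $n$ is an isomorphism after localising at $\ell$. By Theorem \ref{mw}, there is an $\alpha\in\pi_n(B\Gamma^+)$ such that $\la\kappa_{2m-1},\alpha\ra$ is prime to $\ell$.

By Theorem \ref{dww}, the image of $\alpha$ in $K_n(\Z)\otimes R$ is zero. Its image in $\pi_n(B\mathrm U)\simeq\Z$ is $\pm\la\ch_{2m-1}(\mathbb E),\alpha\ra$, which is divisible by $\ell^\nu$ according to \eqref{mumford}. By Theorem \ref{fgv}, the image of $\alpha$ in $\pi_n(BG^+)\otimes R$ is divisible by $\ell^\nu$. After multiplying $\alpha$ by an integer prime to $\ell$, the same is true in $\pi_n(BG^+)$.

Let $Y:=S^{n-1}\cup_{\ell^\nu}e^n$. The collapse map $Y\to S^n$, followed by the map of degree $\ell^\nu$, is null-homotopic. Hence the composite $Y\to S^n\xrightarrow{\alpha}B\Gamma^+$ lifts to $F$. We take for $y$ the image of a generator of $H_n(Y;\Lambda)$.
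\end{proof}

\begin{lemma}\label{onto}
The map $H_n(I;\Lambda)\to H_n(F;\Lambda)$ is surjective.
\end{lemma}

\begin{proof}
Let $F'$ be the homotopy fibre of $B\Gamma\to BG^+$. The map $F'\to F$ is a homotopy pull-back of $B\Gamma\to B\Gamma^+$, so it is a homology equivalence. The fibration $BI\to F'\to A$ gives a spectral sequence
$$
E^2_{p,q}=H_p\big(A;H_q(I;\Lambda)\big)\Longrightarrow H_{p+q}(F;\Lambda).
$$
If $p+q=n$ and $p\geqslant1$, then $2q+1<\ell$ and $p+3q\leqslant 3n-2\leqslant\ell-2$. The two propositions give $E^2_{p,q}=0$. So the edge map is surjective in degree $n$.
\end{proof}

Homology commutes with filtered colimits, so $y$ comes from $H_n(I_g;\Lambda)$ for all large $g$. The order of $\kappa_{2m-1}$ on $I_g$ is therefore divisible by $\ell^\nu$. The same holds on $\bar I_g$, from which the class is pulled back. This proves (b).

For large $g$, the group $H_{n-1}(\mathcal I_g;\Z)$ is finitely generated. Its torsion subgroup is then isomorphic to that of $H^n(\mathcal I_g;\Z)$, which gives (c). Finally, $B_{12}=-691/2730$, $691>66$ and $D_6=1382$, which gives (d).

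\section{Proof of Proposition \ref{vanishing}}\label{secvan}

\subsection{Tensor powers}

Let $W$ be a lattice. An element of $V\otimes W$ is a linear map $W^*\to V$. Pulling back the symplectic form defines a $G$-invariant surjection of sets $V\otimes W\to\bigwedge^2W$, natural in $W$. We call it the Gram map and put
$$
K(W):=\ker\big(R[V\otimes W]\to R[\textstyle\bigwedge^2W]\big).
$$
Let $W_\bullet$ be the bar construction of $W$. Thus $W_s=W^s$, and all the face maps are surjective.

The next lemma is a form of a theorem of Djament \cite{Djament}, whose method goes back to Scorichenko. We give a proof by that method.

\begin{lemma}\label{scor}
The complex $K(W_\bullet)$ has zero hyperhomology over $G$, and also over $A$.
\end{lemma}

\begin{proof}
The second assertion follows from the first. Indeed, $BG^+$ is simply connected, so the lowest non-zero hyperhomology group over $A$ would survive in the Serre spectral sequence. Fix $i$ and put $X(W):=H_i(G;K(W))$. It suffices to show that the complex $X(W_\bullet)$ is acyclic.

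Call $e\in V\otimes W$ {\it generic} if it embeds $W^*$ as an isotropic direct summand. Define $K_g(W)$ as $K(W)$ was defined, with $V_g$ in place of $V$. Every $\xi\in X(W)$ comes from some $H_i(G_g;K_g(W))$.

We claim that if $e\in V^{>g}\otimes W$ is generic, the translation $x\mapsto x+e$ induces the zero map $H_i(G_g;K_g(W))\to X(W)$. Choose a basis of $W$, of cardinality $r$, and regard elements of $V\otimes W$ as $r$-tuples of vectors. Let $\mathcal F$ be the set of pairs $(y,f)$ of $r$-tuples with $\la y_j,f_k\ra=\delta_{jk}$ and $\la f_j,f_k\ra=0$. Such a pair spans a unimodular sublattice. So the fibres of the map $\mathcal F\to\bigwedge^2W$ given by the Gram form of $y$ are single $G$-orbits, with stabilisers conjugate to $G^{>r}$. By Shapiro's lemma and \S\ref{lattices}, the kernel of $R[\mathcal F]\to R[\bigwedge^2W]$ has no $G$-homology. Choose $f$ in $V^{>g}$ with $(e,f)\in\mathcal F$. The translation factors through this kernel by $x\mapsto(x+e,f)$, which proves the claim.

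Now fix $d\geqslant1$. Choose a generic $(e_1,\dots,e_d)\in V^{>g}\otimes W^d$, and let $\sigma(\xi)\in X(W\oplus W^d)$ be the image of $\xi$ under $x\mapsto(x,e_1,\dots,e_d)$. Any two choices are conjugate under $G^{>g}$, which centralises $G_g$ and fixes $V_g$. Hence $\sigma$ is well defined. It commutes with surjections $W\to W'$, because these preserve generic elements.

Let $z_j$ be the endomorphism of $W\oplus W^d$ that sets the $j$-th coordinate of $W^d$ to zero. Let $X^{(d)}(W)$ be the image of the idempotent $\Pi:=\prod_{j=1}^d(1-X(z_j))$, and let $\mu:W\oplus W^d\to W$ be the sum. By the claim,
$$
X(\mu)\,\Pi\,\sigma(\xi)=\sum_{S\subset\{1,\dots,d\}}(-1)^{d-|S|}\Big(x\mapsto x+\sum_{j\in S}e_j\Big)_*\xi=(-1)^d\xi .
$$
The chain complex $X(W_\bullet)$ is thus a retract of $X^{(d)}(W_\bullet)$. The latter is the diagonal of a $(d+1)$-fold simplicial module which vanishes whenever one of the last $d$ indices is zero. By the Eilenberg--Zilber theorem it has no homology in degrees $<d$. Since $d$ is arbitrary, $X(W_\bullet)$ is acyclic.
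\end{proof}

\begin{lemma}\label{tensor}
For every $R$-module $B$ and every $j\leqslant\ell-2$, we have $H_p(A;V^{\otimes j}\otimes B)=0$ for $0<p\leqslant\ell-2$.
\end{lemma}

\begin{proof}
The homology of the complex $R[V\otimes W_\bullet]$ is $\bigwedge^*(V\otimes W)\otimes R$. Since $A$ is acyclic, Lemma \ref{scor} gives a spectral sequence
$$
E^2_{p,j}=H_p\big(A;\textstyle\bigwedge^j(V\otimes W)\otimes R\big)\Longrightarrow
H_{p+j}\big(|\bigwedge^2W_\bullet|;R\big),
$$
natural in $W$. After localising at $\ell$, the simplicial group $\bigwedge^2W_\bullet$ is a direct summand of $W_\bullet\otimes W_\bullet$. It is therefore a $K(\pi,2)$ with $\pi$ free over $R$. So the abutment is torsion-free and concentrated in even degrees.

We now apply Lieberman's trick. Let $k$ be a primitive root modulo $\ell$. Multiplication by $k$ on $W$ acts by $k^j$ on the $j$-th row. It acts by $k^2$ on $\pi$, hence by $k^s$ on the abutment in degree $s$. The number $k^j-k^{j'}$ is a unit of $R$ when $0<|j-j'|<\ell-1$. Thus, for $p,j\leqslant\ell-2$, all differentials entering or leaving the position $(p,j)$ vanish. It follows that $E^2_{p,j}$ is a subquotient of the abutment in degree $p+j$, and so
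$$
(k^p-1)\cdot E^2_{p,j}=0 .
$$
This gives $E^2_{p,j}=0$ for $0<p\leqslant\ell-2$. Moreover, $E^2_{0,j}$ is a submodule of the abutment and is therefore torsion-free.

The module $V^{\otimes j}$ is a direct summand of $\bigwedge^j(V\otimes\Z^j)$. The universal coefficient theorem now gives the lemma.
\end{proof}

\subsection{Modules of degree at most one}

This subsection and the next prove a variant, for tame modules, of the classification of weakly polynomial functors by Djament and Vespa \cite{DV}.

Let $M$ be tame and let $y\in M$ be fixed by $G^{>h}$. For an isometric embedding $u:V_h\to V$, put $u_*y:=\gamma y$, where $\gamma\in G$ is any extension of $u$. This does not depend on $\gamma$.

\begin{lemma}\label{deg0}
A tame module of degree $\leqslant 0$ is trivial. Consequently, if $M$ is tame of degree $\leqslant d$, then $G^{>d}$ acts trivially on $\eps_dM$.
\end{lemma}

\begin{proof}
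The element $s_1$ acts trivially and conjugates $E(a_1,a_2)$ to its inverse. So $E(a_1,2a_2)$ acts trivially. By \eqref{eichler}, its commutator with $E(a_1,b_2)$ is $t_{a_1}^{\pm4}$. Since $t_{a_1}$ is unipotent and $4$ is invertible, $t_{a_1}$ acts trivially, and hence so does $G$. For the second assertion, apply the first to $\eps_dM$ as a module over $G^{>d}\simeq G$.
\end{proof}

\begin{lemma}\label{deg1}
A tame module $N$ of degree $\leqslant1$ is isomorphic to $N_0\oplus(V\otimes C)$, where $N_0$ and $C$ are trivial modules.
\end{lemma}

\begin{proof}
The eigenspace decomposition for the $s_i$ reads $N=N_0\oplus\bigoplus_{i\geqslant1}N_i$, with $N_i=\eta_iN$. The submodules $N_0$ and $\bigoplus_{i\geqslant1}N_i$ are $G$-stable, being the eigenspaces of $(-\mathrm{id})_*$. By Lemma \ref{deg0}, $N_0$ is trivial, so we may suppose $N_0=0$. The same lemma shows that the pointwise stabiliser of $L_i$ acts trivially on $N_i$. We identify each $N_i$ with $N_1$ by permuting the handles.

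For an isometric embedding $u:L_1\to V$, let $[u]\in\End(N_1)$ be the $N_1$-component of $u_*:N_1\to N$. It does not change if $u$ is composed with an element of $G^{>1}$. Suppose that $V'$ is a sum of handles other than $L_1$, that $v:L_1\to L_1\oplus V'$ is isometric, and that $\gamma\in G$ fixes $V'$ pointwise. Then
\begin{equation}\label{mult}
[\gamma v]=[\gamma|_{L_1}]\,[v].
\end{equation}

{\it Step 1: if $x\in L_1$ is primitive and $j>1$, then $\beta:=[E(x,a_j)|_{L_1}]$ is the identity.} We have $(t_{a_1}-1)(t_{a_2}-1)N=0$, because $(t_{a_2}-1)N\subset N_2$. By conjugation, $(t_y-1)(t_{y'}-1)N=0$ for any two distinct vectors $y,y'$ among $x$, $a_j$, $x+a_j$ ($j>1$). These transvections commute and $t_x-1$ is nilpotent. So for large $k$,
$$
\prod_{j=2}^{k+1}\big(E(x,a_j)-1\big)N=0 .
$$
Expand this product. Each term other than $\pm1$ is $\pm E(x,\sum_{j\in S}a_j)$ with $S\neq\emptyset$, and $\sum_{j\in S}a_j$ is conjugate to $a_2$ under $G^{>1}$. The component $N_1\to N_1$ of the product is therefore $(-1)^k(1-\beta)$. Hence $\beta=1$.

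{\it Step 2: $[u]$ depends only on the $L_1$-component $u_1\in\End(L_1)$ of $u$.} Write $u=u_1+u'$ and choose two handles $L_j,L_k$ ($j,k>1$) orthogonal to the image of $u$. By Step 1 and \eqref{mult}, we may add $a_j$ to $u'(a_1)$ and $a_k$ to $u'(b_1)$ without changing $[u]$. After this change, the vectors $u'(a_1),u'(b_1),b_j,b_k$ span a unimodular sublattice of $V^{>1}$. Their Gram matrix depends only on $u_1$. So $u'$ is now determined by $u_1$ up to $G^{>1}$.

Any linear map from a symplectic lattice to a finite sum of handles can be made isometric by adding a component in further handles. We may therefore define $\rho:\End(L_1)\to\End(N_1)$ by $\rho(u_1):=[u]$. We have $\rho(1)=1$, and $\rho$ is multiplicative by \eqref{mult}.

{\it Step 3: $\rho$ is additive.} Choose an isometric $v:L_1\to L_1\oplus L_2\oplus V'$ whose first two components are the identity matrix. Choose $\gamma\in G$ that fixes $V'$ pointwise and has prescribed blocks $\gamma_{11}=u_1$ and $\gamma_{12}=u_2$. The $L_1$-component of $\gamma v$ is $u_1+u_2$, while $[\gamma v]=\rho(u_1)+\rho(u_2)$.

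Thus $N_1$ is a module over the matrix ring $\End(L_1)$, and so $N_1\simeq L_1\otimes C$. Each $\gamma\in G$ acts on $\bigoplus N_i$ by the matrix $(\rho(\gamma_{ij}))$. This identifies $N$ with $V\otimes C$.
\end{proof}

\subsection{The general case}

\begin{lemma}\label{top}
Let $M$ be tame of degree $\leqslant d$, where $1\leqslant d<\ell$. There is an $R$-module $B$, a direct summand $T'$ of the $G$-module $V^{\otimes d}\otimes B$, and a $G$-map $M\to T'$ whose kernel and cokernel have degree $\leqslant d-1$.
\end{lemma}

\begin{proof}
Let $B:=\eps_dM$ and let $T:=V^{\otimes d}\otimes B$, with $G$ acting on the first factor only. Let $\tau:V\to V^{>d}$ be the shift by $d$ handles. For linear forms $\phi=(\phi_1,\dots,\phi_d)$ on $V$, define an isometric embedding and an element of $B$ by
$$
u_\phi(v):=\tau(v)+\sum_{i=1}^d\phi_i(v)a_i,\qquad
\theta(y)(\phi):=\eps_d\,u_{\phi*}y\quad(y\in M).
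$$
If $y$ is fixed by $G^{>h}$, then $\theta(y)(\phi)$ depends only on the restrictions $\phi_i|_{V_h}$.

We check that $\theta(y)$ is additive in $\phi_1$; the other variables are treated in the same way. Let $x\in\tau(V_h)$ be defined by $\la\tau(v),x\ra=\phi_1(v)$ for $v\in V_h$. Then
$$
\theta(y)(\phi)=\eta_1E(x,a_1)\,y',\qquad
y':=\eta_2\cdots\eta_d\,u_{(0,\phi_2,\dots,\phi_d)*}y .
$$
The module $\eta_2\cdots\eta_dM$ is tame of degree $\leqslant1$ for the group of the handles other than $L_2,\dots,L_d$. Moreover, $y'$ is fixed by $s_1$. By Lemma \ref{deg1}, we can write $y'=y_0+\sum v_k\otimes c_k$ with $y_0$ invariant and $v_k\in V^{>d}$. Then $\theta(y)(\phi)=\sum\la v_k,x\ra\, a_1\otimes c_k$, which is additive in $x$.

We thus obtain a map $\theta:M\to T$. For $\gamma\in G$ we have $u_\phi\gamma=\gamma'u_{\phi\gamma}$ with $\gamma'\in G^{>d}$. So $\theta$ is $G$-equivariant, by Lemma \ref{deg0}.

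Next we show that $\theta|_B$ has an $R$-linear left inverse. Suppose that each $\phi_i$ vanishes on the handles other than $L_i$. Then $u_\phi|_{V_d}$ extends to $\gamma_1\cdots\gamma_d$ with $\gamma_i\in\Sp(L_i\oplus L_{i+d})$. For $y\in B$ we get
$$
\theta(y)(\phi)=(\eta_1\gamma_1)\cdots(\eta_d\gamma_d)\,y .
$$
Lemma \ref{deg1}, applied to $\prod_{j\leqslant d,\,j\neq i}\eta_j\cdot M$, identifies $B$ with $L_i\otimes C$. Under this identification, $\eta_i\gamma_i$ acts through the endomorphism $v\mapsto\phi_i(v)a_i$ of $L_i$. Let $P_i$ and $Q_i$ be the operators on $B$ obtained from the coordinate forms $\phi_i=a_i^*$ and $\phi_i=b_i^*$. If $w_i\in\Sp(L_i)$ sends $a_i$ to $b_i$, then $P_i+w_iQ_i=1$. Operators with different indices commute. Expanding $\prod_i(P_i+w_iQ_i)=1$ therefore recovers $y$ linearly from $\theta(y)$.

Finally,
$$
\eps_dT\simeq(L_1\otimes\cdots\otimes L_d)\otimes R[\SG_d]\otimes B .
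$$
The group ring of $\mathrm{SL}_2(\Z)\wr\SG_d\subset G_d$ acts on this module through its quotient
$$
\mathcal A:=\End(L_1\otimes\cdots\otimes L_d)\otimes R[\SG_d].
$$
The $\mathcal A$-submodule $\theta(B)$ is a direct summand over $R$. Since $d!$ is invertible, Morita equivalence and averaging show that it is a direct summand over $\mathcal A$. Now $\End_{\mathcal A}(\eps_dT)=R[\SG_d]\otimes\End_R(B)$, where $\SG_d$ permutes the positions of the tensor factors. This algebra acts on all of $T$ and commutes with $G$. A projector onto $\theta(B)$ therefore extends to a $G$-equivariant projector $T\to T'$. The composite $M\to T'$ is an isomorphism on the images of $\eps_d$, so $\eps_d$ annihilates its kernel and cokernel.
\end{proof}

We now prove Proposition \ref{vanishing} by induction on $d$. For $d=0$, the module is trivial and $A$ is acyclic. Suppose that $d\geqslant1$ and $0<p\leqslant\ell-2-d$. Let $M'$, $M''$ and $Q$ be the kernel, image and cokernel of $M\to T'$. By induction, $H_{p+1}(A;Q)=0$ and $H_p(A;M')=0$. By Lemma \ref{tensor}, $H_p(A;T')=0$. The long exact sequences give first $H_p(A;M'')=0$ and then $H_p(A;M)=0$.

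\section{Proof of Proposition \ref{torelli}}\label{sector}

The image of $H_q(I_h;\Lambda)$ in $H_q(I;\Lambda)$ is fixed by $G^{>h}$, because mapping classes with disjoint supports commute. By the universal coefficient sequence, it is then enough to treat $\Lambda=R$. Corollary \ref{bordered} shows that $H_q(I;R)$ is tame. We first prove that its degree is finite, and then we bound it.

\subsection{Finiteness of the degree}

\begin{lemma}\label{nilp}
Suppose that $e:=2q+1<\ell$ and that $g$ is large enough for Corollary \ref{bordered} to apply. Let $U_0\subset V_g$ be isotropic and let $a\in U_0$. Let $J$ be the augmentation ideal over $R$ of the abelian group $U:=\{E(a,w):w\in U_0\}$. Then $J^{6e}H_q(I_g;R)=0$.
\end{lemma}

\begin{proof}
Let $Q$ be one of the six quotients in Corollary \ref{bordered}, tensored with $R$. Each $u\in U$ is a product of commuting transvections and their inverses, so it is unipotent on $Q$. Hence $u+1$ is invertible on $Q$. By \eqref{eichler} we have $(u^2-1)^eQ=0$, and therefore $(u-1)^eQ=0$. Since $e!$ is invertible, the elements $(u-1)^e$ span $J^e/J^{e+1}$. Thus $J^eQ=J^{e+1}Q$. But $J$ acts nilpotently on $Q$, because $U$ is finitely generated and abelian. So $J^eQ=0$.
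\end{proof}

\begin{lemma}\label{fg}
Suppose that $\ell>2q+1$. For some $h$, the submodule of $\mathcal H_q$ consisting of the terms of genus $\geqslant h$ is finitely generated as an FI-module.
\end{lemma}

\begin{proof}
We argue by induction on $q$ and write $M:=\mathcal H_q$. The modules $\mathcal H_j$ with $j<q$ are polynomial, by the induction hypothesis. Theorem \ref{central} then gives $\tilde H_{-1}(M)_g=0$ for large $g$. So we can choose $h\geqslant1$ such that, for every $g\geqslant h$, Corollary \ref{bordered} applies and the image of $M_h$ generates $M_g$ as a $G_g$-module.

Write $V_g=V_h\oplus W$. By a {\it letter} we mean an element of $G_h$, or an element $E(a,w)$ with $a\in\{a_i,b_i:i\leqslant h\}$ and $w\in W$. The letters generate $G_g$ together with $\Sp(W)$. The set of letters is stable under inversion and under conjugation by $\Sp(W)$, and $\Sp(W)$ fixes the image of $M_h$. So $M_g$ is spanned by the translates of this image by words in the letters.

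For $g=3h$, words of length at most some $b$ suffice, because $M_{3h}$ is finitely generated. The same $b$ works for all $g\geqslant3h$. Indeed, any $2h$ vectors of $W$ can be moved into the first $2h$ handles of $W$ by an element of $\Sp(W)$. Hence $M_g$ is spanned by the $\Sp(W)$-translates of the image of $M_{3h}$.

By \eqref{eichler}, a letter $E(a,w)$ equals $t_a^kE(a,w^+)E(a,w^-)$ for some $k$, where $w^+$ is a combination of the $a_j$ and $w^-$ is a combination of the $b_j$ ($j>h$). Let $w_j^\pm$ be the component of $w^\pm$ in $L_j$, and expand
$$
E(a,w^\pm)=\prod_{j>h}\Big(1+\big(E(a,w_j^\pm)-1\big)\Big).
$$
By Lemma \ref{nilp}, the terms involving at least $6e$ indices $j$ annihilate $M_g$. It follows that $M_g$ is spanned by the images of the modules $M(V_h\oplus\bigoplus_{j\in S}L_j)$ with $|S|\leqslant12eb$. These are finitely generated over $R$, and the bound on $|S|$ does not depend on $g$.
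\end{proof}

By Lemma \ref{fg}, there is an $s$ such that $H_q(I;R)$ is spanned by elements that come from at most $s$ handles. Such an element is fixed by one of $s_1,\dots,s_{s+1}$. So $H_q(I;R)$ has degree $\leqslant s$.

\subsection{The bound $3q$}

Let $\Gamma(d)\subset\Gamma$ be the preimage of $G^{>d}$. The group $\Delta:=\la s_1,\dots,s_d\ra$ acts on the homology of $\Gamma(d)$, through conjugation by lifts.

\begin{lemma}\label{partial}
If $d>3q$, then $\eps_dH_q(\Gamma(d);R)=0$.
\end{lemma}

\begin{proof}
The group $\Gamma(d)$ is the stabiliser of the orthogonal projection $V\to V_d$. Let $Z:=\Omega_0^\infty(\MT\wedge\mathbb T_{d+})$, with $\Delta$ acting through $\mathbb T_d$. Theorem \ref{grw} gives a $\Delta$-equivariant isomorphism $H_*(\Gamma(d);R)\simeq H_*(Z;R)$.

Say that an $R[\Delta]$-module has {\it weight} $\leqslant w$ if every character occurring in it is non-trivial on at most $w$ of the $s_i$. Weights are subadditive for tensor and torsion products. The module $H_i(\mathbb T_d;R)$ has weight $\leqslant i$, and $\MT$ has no homotopy below degree $-2$. The Atiyah--Hirzebruch spectral sequence thus shows that $\pi_j(Z)\otimes R$ has weight $\leqslant j+2\leqslant3j$ for $j\geqslant1$.

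Let $\pi$ be the part of $\pi_j(Z)\otimes R$ on which $\Delta$ acts by a character $\chi$. The reduced homology of $K(\pi,j)$ lies in degrees $\geqslant j$ and involves only the characters $1$ and $\chi$. So $H_i(K(\pi,j);R)$ has weight $\leqslant3i$. By the K\"unneth formula and the Serre spectral sequences of the Postnikov tower, $H_q(Z;R)$ has weight $\leqslant3q<d$.
\end{proof}

We finish the proof of Proposition \ref{torelli} by induction on $q$. Suppose that $H_q(I;R)$ does not have degree $\leqslant3q$. Since its degree is finite, there is a largest $d$ such that $B:=\eps_dH_q(I;R)\neq0$, and $d>3q$. By Lemma \ref{deg0}, $G^{>d}$ acts trivially on $B$. Apply the idempotent $\eps_d$ to the spectral sequence
$$
H_p\big(G^{>d};H_j(I;R)\big)\Longrightarrow H_{p+j}(\Gamma(d);R).
$$
The rows with $j<q$ vanish, by the induction hypothesis. Hence
$$
\eps_dH_q(\Gamma(d);R)\simeq H_0(G^{>d};B)=B\neq0 .
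$$
This contradicts Lemma \ref{partial}, and the proof is complete.

\end{document}
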